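# Descendent integrals on moduli of sheaves on surfaces, and the Mariño–Moore conjecture in every rank

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a closed formula for all descendent integrals on moduli spaces of stable sheaves, of any positive rank, on a projective surface with $b_1=0$ and $p_g>0$. It proves the algebraic Mariño–Moore conjecture, in Göttsche's explicit form, and the Göttsche–Kool conjecture on virtual Segre numbers. In rank one the formula holds on every surface and proves the Göttsche–Mellit conjecture.

## 1. Introduction

Let $S$ be a smooth connected complex projective surface, with $K=K_S$ and $\chi=\chi(\mathcal O_S)$. Except in statements about Hilbert schemes of points, assume $b_1=0$ and $p_g>0$.

Let $\mathcal M$ be the moduli space of Gieseker $H$-semistable sheaves of rank $\rho$ with Chern classes $\xi\in\operatorname{Pic}S$ and $c_2$. Assume that it contains no strictly semistable sheaves. It has a virtual class of dimension
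$$\mathrm{vd}=2\rho c_2-(\rho-1)\xi^2-(\rho^2-1)\chi .$$
Let $\bar{\mathbb E}=\mathbb E\otimes(\det\mathbb E)^{-1/\rho}$ be the normalized universal sheaf. We use only its Chern character, which is defined even if $\mathbb E$ does not exist. Let $\pi$ be the projection along $S$, and put $\mu(\alpha)=-\pi_*(\alpha\,\mathrm{ch}_2\bar{\mathbb E})$. Write $SW(a)$ for the Seiberg–Witten invariant of the class $2a-K$, and $\varepsilon=e^{2\pi i/\rho}$.

### Previous results

Mariño and Moore [MM] predicted that Donaldson invariants of every rank are given by a formula in Seiberg–Witten invariants. Göttsche [G] conjectured a fully explicit algebraic version. Göttsche and Kool [GK, Conj. 2.8] conjectured a generalization to Segre numbers. The best results I know are the following.

- Mochizuki [Mo] reduced descendent integrals to iterated residues of unevaluated integrals over products of Hilbert schemes.
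- Göttsche, Nakajima and Yoshioka [GNY] evaluated these for rank 2 Donaldson invariants.
- Oberdieck [Ob] treated K3 surfaces in every rank.
- Kool, Manschot and Thomas [KMT] proved part of the Segre conjecture in rank 2.
- Joyce [J] announced a structure theorem in every rank in terms of universal functions. The Segre series are studied by physical methods in [FuM, FS].
- In rank one, four of the five universal Segre series are known [MOP, GM]. Göttsche and Mellit [GM] conjectured the fifth and checked it to order 49.

### New results

Theorem A in §2 evaluates every descendent integral on $\mathcal M$. Theorem B does the same for $S^{[n]}$, for every surface. They have three consequences.

**Corollary 1 (Mariño–Moore conjecture, in the form of [G]).** Put
$$\beta_{jk}=\frac{\sin\frac{(k+j)\pi}{2\rho}}{\sin\frac{|k-j|\pi}{2\rho}},\qquad B=\rho\prod_{0<j<k<\rho}2\sin\frac{(j+k)\pi}{2\rho}.$$
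Then $\int_{[\mathcal M]^{\rm vir}}e^{\mu(L)+u\mu(\mathrm{pt})}$ is the coefficient of $q^{\rm vd}$ in
$$\rho^{2-\chi}B^{K^2}e^{(L^2/2+\rho u)q^2}\sum_{a_1,\dots,a_{\rho-1}}\prod_j SW(a_j)\,\varepsilon^{ja_j\xi}e^{q\sin(\pi j/\rho)(K-2a_j)L}\prod_{j<k}\beta_{jk}^{-(a_j-a_k)^2}.$$
Moreover, $B$ equals Göttsche's constant $\sum_{I\subset\{1,\dots,\rho-1\}}\prod_{j\in I,k\notin I}\beta_{jk}$.

**Corollary 2 (Göttsche–Kool Segre conjecture).** Let $\alpha\in K(S)$ have rank $s$, and let $\alpha_{\mathcal M}=-R\pi_*(\alpha\otimes\bar{\mathbb E})$. Put
$$A=1+(1-\tfrac s\rho)t^2,\quad \hat A=A+t^2,\quad \phi=(1-\tfrac s\rho)(2-\tfrac s\rho)t^2,\quad q=tA^{(1-s/\rho)/2}.$$
Then $\int_{[\mathcal M]^{\rm vir}}c(\alpha_{\mathcal M})e^{\mu(L)+u\mu(\mathrm{pt})}$ is the coefficient of $q^{\rm vd}$ in
$$\rho^{2-\chi}\,\mathsf V^{c_2(\alpha)}\mathsf W^{c_1(\alpha)^2}\mathsf X^{\chi}\mathsf Y^{c_1(\alpha)K}\mathsf Z^{K^2}e^{t^2\left(AL^2/2+c_1(\alpha)L+\rho u(1+\phi/2)\right)+LK\,\mathsf S}$$
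$$\times\sum_{a_1,\dots,a_{\rho-1}}\prod_jSW(a_j)\,\varepsilon^{ja_j\xi}\,\mathsf Y_j^{c_1(\alpha)a_j}e^{a_jL\,\mathsf S_j}\prod_{j\le k}\mathsf Z_{jk}^{a_ja_k},$$
where
$$\mathsf V=A^{\rho-s}\hat A^s,\quad \mathsf W^2=A^{s-\rho-1}\hat A^{1-s},\quad \mathsf X^2=A^{s^2-(\rho+1/\rho)s}\hat A^{1-s^2}/(1+\phi).$$
The other series depend only on $\rho,s$ and are algebraic functions.

**Corollary 3 (Göttsche–Mellit conjecture).** For any $S$ and $\alpha$ of rank $k+1$, write
$$\sum_n q^{2n}\int_{S^{[n]}}c(\alpha^{[n]})=A_0^{c_2(\alpha)}A_1^{\chi(\det\alpha)}A_2^{\chi/2}A_3^{c_1(\alpha)K-K^2/2}A_4^{K^2}.$$
Let $k\ge2$ and $q^2=-b^2(1-kb^2)^{k-1}$. Let $\alpha_1,\dots,\alpha_{k-1}$ be the solutions of $b^2=x^{k-1}(1-x)^2/(1-x^k)^2$ that vanish at $b=0$. Then
$$(A_4A_3^k)^8=\frac{(1-k^2b^2)^3}{(1-b^2)^{3k^2}}\Big(\prod_{i,j}(1-\alpha_i\alpha_j)\prod_{i\ne j}(1-\alpha_i^k\alpha_j^k)\Big)^2 .$$

By the Segre–Verlinde correspondence and the symmetry $k\mapsto-k$ in [GM], Corollary 3 also completes the computation of $\chi(S^{[n]},\mathcal L)$ for all determinant line bundles $\mathcal L$. We do not treat the higher rank Verlinde conjecture of [GK], or the comparison of algebraic and gauge-theoretic Donaldson invariants.

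### Method

We use the idea of Oprea and Pandharipande [OP]. An Euler class cuts a Hilbert scheme down to a symmetric product of a curve. Universality replaces the curve by $\mathbb P^1$. Lagrange–Bürmann inversion then sums the series at a root of an equation, and the answer is regular because it is symmetric in all the roots.

Applied to Mochizuki's formula, this adds one root each time the rank increases. The remaining residue is then evaluated by Cauchy's formula. Moving that residue follows the rank 2 argument of [GNY].

## 2. The formula

**Descendents.** For a $K$-theory class $\mathcal E$ on a product with $S$, and $\alpha\in H^{2i}(S,\mathbb C)$, put
$$p(\alpha x^k)=k!\,\pi_*(\alpha\,\mathrm{ch}_{k+2-i}\mathcal E).$$
This has complex degree $k$. Extend $p$ linearly to power series. An *insertion* is a triple of convergent series $V,F\in\mathbb C\{x\}$ and $G\in H^2(S)\otimes\mathbb C\{x\}$. Put
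$$\Phi(\mathcal E)=\exp p(-V+G+F\,\mathrm{pt}).$$
Every polynomial in descendents is a combination of derivatives of $\Phi$ with respect to the insertion. Write $e^u$ for a line bundle with first Chern class $u$ on the other factor. For $E\in K(S)$,
$$\Phi(Ee^u)=\exp\big(\operatorname{rk}(E)F(u)+c_1(E)G(u)-\mathrm{ch}_2(E)V(u)\big).\tag{1}$$

**Fourier coefficients.** For small $c,\gamma$, substitute $x=c+\gamma(z+z^{-1})$, with $z=e^\theta$. For a germ $g(x)$ write $g[z]=g(x(z))=\sum_{k\in\mathbb Z}g_kz^k$, and put
$$g_\pm(z)=\sum_{k\ge1}g_kz^{\pm k},\qquad\langle g,h\rangle=\sum_{k\ge1}kg_kh_k,\qquad \operatorname{ev}g=\sum_{k\ge1}g_{2k}.$$
Classes in $H^2(S)$ are multiplied by the intersection form. Primes denote derivatives. For $|u|<1$, the function $\lambda_u=\log(1-uz)+\log(1-u/z)$ satisfies
$$\langle g,\lambda_u\rangle=-g_+(u),\qquad\langle\lambda_u,\lambda_v\rangle=-\log(1-uv),\qquad\operatorname{ev}\lambda_u=\tfrac12\log(1-u^2).\tag{2}$$

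**The roots.** Put
$$r=\rho-1,\quad U=\tfrac12(V_--V_+),\quad y=\rho\theta+U,\quad\Omega=\rho c-\gamma V_1,\quad\Lambda=\gamma^{2\rho}e^{-V_0}.$$
Let $\delta$ be a further small parameter. There is a unique factorization
$$\mathcal N(z):=2\sinh y-\frac{2\delta}{\gamma}\sinh(y-\theta)=(z-z^{-1})\prod_{j=1}^{r}(z+z^{-1}-z_j-z_j^{-1})\;e^{M[z]}\tag{3}$$
in which $M(x)$ and $\prod_j(x-x(z_j))$ are holomorphic in $(x,c,\gamma,\delta)$, and $M$ and the $x(z_j)$ vanish at the origin.

Indeed, $\gamma^\rho\mathcal N$ is an antisymmetric holomorphic function of $\gamma z$ and $\gamma/z$. Its quotient by $\gamma z-\gamma/z$ is therefore holomorphic in $(x,c,\gamma^2,\delta)$. This quotient is $x^r(1+O(x))$ at $c=\gamma=\delta=0$, so Weierstrass preparation applies.

Define $\Gamma=G+K(M-V_0/2)$ and
$$\Xi=\rho F_0-\langle F,V\rangle-\frac\chi2\big(\langle V,V\rangle+M[1]+M[-1]\big)-\frac12\langle\Gamma,\Gamma\rangle+K\operatorname{ev}\Gamma .$$
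For classes $a_j$, abbreviate
$$\tilde a_j=K-2a_j,\qquad P_{jk}=(K-a_j-a_k)^2,\qquad Q_{jk}=(a_j-a_k)^2 .$$

In the two theorems, set $\delta=0$ and define $c,\gamma$ as series in $q$ by
$$\Omega=0,\qquad\gamma=iq\,e^{V_0/2\rho}.$$
Label the roots $z_j=e^{i\vartheta_j}$ so that $\vartheta_j=\pi j/\rho+O(q)$. Then $y=\pi ij$ at $\theta=i\vartheta_j$.

**Theorem A.** $\displaystyle\int_{[\mathcal M]^{\rm vir}}\Phi(\bar{\mathbb E})=\rho^2\,[q^{\rm vd}]\,\mathcal R$, where
$$\mathcal R=e^{\Xi+\chi(\rho^2-1)V_0/2\rho}\sum_{a_1,\dots,a_r}\prod_{j<k}\Big(2\sin\frac{\vartheta_k+\vartheta_j}2\Big)^{P_{jk}}\Big(2\sin\frac{\vartheta_k-\vartheta_j}2\Big)^{Q_{jk}}$$
$$\times\prod_jSW(a_j)\,\varepsilon^{ja_j\xi}(2\sin\vartheta_j)^{K^2-\chi}\,e^{(K-a_j)\Gamma_+(z_j)+a_j\Gamma_-(z_j)-K\tilde a_jU(z_j)/2}.$$

**Theorem B.** Let $S$ be any smooth projective surface and $\mathcal I$ the universal ideal sheaf. With $\rho=1$,
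$$\sum_nq^{2n}\int_{S^{[n]}}\Phi(\mathcal I)=e^{\Xi}.$$

**A Jacobian.** Put $J=(-1)^re^{M[1]+M[-1]}\prod_j(z_j^{-1}-z_j)^2$. For $\delta=0$, (3) gives $J=y_\theta|_{z=1}\cdot y_\theta|_{z=-1}$. We have
$$\partial_cg_k=(g')_k,\quad\partial_\gamma g_k=(g')_{k-1}+(g')_{k+1},\quad kg_k=\gamma\big((g')_{k-1}-(g')_{k+1}\big).$$
These give $y_\theta|_{z=\pm1}=\rho-\gamma(V')_1\mp\gamma(V')_0$ and $\partial(\Omega,\log\Lambda)/\partial(c,\log\gamma)=2J$. So for $\delta=0$, on a level set of $\Omega$,
$$d\log\Lambda=\frac{2J}{\partial_c\Omega}\,\frac{d\gamma}\gamma .\tag{4}$$

## 3. Reduction to curves

We use universality in the following form. Consider the generating series of $\int_{S^{[n]}}\Phi(\mathcal I)$, or of $\int_{S^{[n]}}\mathrm{Eu}(\mathcal O(a)^{[n]})\Phi(\mathcal I(a))$. Its logarithm is a linear combination of $c_2(S)$, the coefficients of $F$, and the intersection numbers among $K$, $a$ and the coefficients of $G$. The coefficients of this combination depend only on $V$. This is [EGL, Theorems 4.1, 4.2], whose proof applies unchanged with arbitrary even cohomology classes in place of Chern characters.

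**Lemma 4.** Let $\Psi$ be the class attached to an insertion, let $a\in\operatorname{Pic}S$, and put $\varphi(h)=\Psi(-\mathcal O_{\rm pt}e^{-h})$. Then
$$\int_{S^{[n]}}\mathrm{Eu}(\mathcal O(a)^{[n]})\Psi(\mathcal I(a))=[h^n]\ \varphi^n\Big(1-\frac{h\varphi'}\varphi\Big)^{1+a(a+K)/2}\Psi\big(\mathcal O+(\mathcal O(a)-\mathcal O)e^{-h}\big).$$

*Proof.* The Lagrange–Bürmann formula states that
$$\sum_nt^n[h^n]\varphi^ng=\frac g{1-h\varphi'/\varphi}\quad\text{at }h=t\varphi(h).\tag{5}$$
Divide both sides of the lemma by $\Psi(\mathcal O(a))$ and form generating series. On the right, the logarithm is linear in $a^2$, $aK$ and the coefficients of $aG$, by (1) and (5). The same holds on the left by universality. No other numbers occur there, because $\mathrm{Eu}(\mathcal O^{[n]})=0$ for $n>0$.

It therefore suffices to let $a$ be the class of a line or a smooth conic $C\subset\mathbb P^2$. Then $1+a(a+K)/2=0$. The equation of $C$ gives a section of $\mathcal O(a)^{[n]}$ with zero scheme $C^{[n]}=\mathbb P^n$. The universal divisor on $C\times\mathbb P^n$ has class $n\,\mathrm{pt}+h$. So $\mathcal I(a)$ restricts to $\mathcal O+(\mathcal O(a)-\mathcal O-n\mathcal O_{\rm pt})e^{-h}$, which proves the formula. ∎

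For each $n$ this is a polynomial identity in finitely many Taylor coefficients and exponentials of constant terms. It therefore holds with coefficients in any complete local $\mathbb C$-algebra.

## 4. Proof of Theorem B

We expand Nekrasov's loop equation [N] to second order, as one does for matrix models. The leading term is that of Marshakov and Nekrasov [MN]. Here $\rho=1$ and $\Lambda=-q^2$. A dot denotes $\Lambda\,d/d\Lambda$, and $\oint$ includes the factor $1/2\pi i$.

### 4.1. The loop equation

Give the coordinate functions on $\mathbb C^2$ weights $\epsilon_1,\epsilon_2$, and put $\kappa=\epsilon_1+\epsilon_2$ and $\hbar=\epsilon_1\epsilon_2$. For a monomial ideal $I$ of colength $|I|$, write its derived fibre at the origin as $I_0=\sum\pm e^b$. Put $\mathrm{tr}_If=\sum\pm f(b)$ and $Y_I(x)=\prod(x-b)^{\pm1}$. For a germ $f$ with $f''=-V$, define
$$\mathcal F(f)=\hbar\log\sum_I(-\Lambda)^{|I|}\frac{e^{\mathrm{tr}_If/\hbar}}{\mathrm{Eu}(T_I)},$$
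and let $\mathbf E$ denote the normalized average with these weights.

Adding a box of weight $b$ multiplies $e^{\mathrm{tr}_If/\hbar}$ by $e^{\hat V(b)}$, where
$$\hat V(x)=-\hbar^{-1}\big(f(x+\kappa)-f(x+\epsilon_1)-f(x+\epsilon_2)+f(x)\big).$$
The loop equation says that
$$\mathbf E\big[Y(x+\kappa)+\Lambda e^{\hat V(x)}/Y(x)\big]\ \text{ has no poles in }x.\tag{6}$$
To see this, let $I^+$ be obtained from $I$ by adding that box. Then $T_{I^+}-T_I=e^bI_0^\vee+e^{-b-\kappa}I_0^+$. Hence
$$\frac{\operatorname{Res}_{x=b}Y_{I^+}(x+\kappa)}{\mathrm{Eu}(T_{I^+})}=\frac{\operatorname{Res}_{x=b}Y_I(x)^{-1}}{\mathrm{Eu}(T_I)},$$
so the poles cancel in pairs.

With $L_x=\log(x-\cdot)$, we have
$$\mathbf E[Y(x)^{\pm1}]=\exp\hbar^{-1}\big(\mathcal F(f\pm\hbar L_x)-\mathcal F(f)\big).\tag{7}$$
Integrating (6) over a fixed small circle gives $\dot{\mathcal F}=-\Lambda\oint e^{\hat V}\mathbf E[1/Y]\,dx$. By (7) and induction on the power of $\Lambda$, the coefficients of $\mathcal F$ are regular at $\epsilon=0$. By the same induction, their Taylor coefficients are polynomials in $e^{V(0)}$ and the coefficients of $f$. Thus
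$$\mathcal F=\mathcal F^{(0)}+\kappa\mathcal F^{(1)}+\hbar\mathcal F^{(2)}+\kappa^2\mathcal F^{(3)}+O(\epsilon^3).$$
Expand $W(x)=d\mathcal F(L_x)=\mathbf E[\log Y(x)]$ in the same way. Then
$$W=\log x+\dot{\mathcal F}x^{-2}+O(x^{-3}),\qquad d\mathcal F(g)=\oint g\,dW.$$

We work with series in $\Lambda^{1/2}$ whose coefficients are Laurent series in $x$, on the branch $\gamma z=x+O(\Lambda)$. Call a series *regular* if it has no negative powers of $x$. Symmetric holomorphic functions of $\gamma z,\gamma/z$ are regular.

Put $\eta=dx/d\theta=\gamma(z-z^{-1})$. Then $\eta/\sinh y=2\gamma e^{-M}$ is regular. Consequently, if $X=O(x^{-2})$ and $X\sinh y$ is regular, then $X=0$. This gives uniqueness in the linear equations below.

### 4.2. Orders zero and one

At order zero, (6) says that $e^{W^{(0)}}+\Lambda e^{V-W^{(0)}}$ is regular. This determines $W^{(0)}=\log x+O(x^{-2})$ inductively in $\Lambda$. The solution is
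$$W^{(0)}=\log(\gamma z)+V_-=\tfrac12(\log\Lambda+V)+y.$$
Indeed, its $x^{-1}$ coefficient is $-\Omega=0$, and $\gamma ze^{V_-}+\gamma z^{-1}e^{V_+}$ is symmetric.

The variation $X$ of $W^{(0)}$ in a direction $g$ makes $(X+g''/2)\sinh y$ regular. Hence $X=-\partial_x(g')_-$. Therefore
$$d\mathcal F^{(0)}(g)=g_0-\langle g,V\rangle,\qquad d^2\mathcal F^{(0)}(g,h)=-\langle g',h'\rangle .\tag{8}$$
In particular $d^2\mathcal F^{(0)}(L_x,L_x)=-\gamma^2/\eta^4$. The dot is the variation in the direction $-x^2/2$. So at fixed $x$ we have $\dot y=-\eta'/2=-\frac12\coth\theta$.

Next, $\hat V(x-\kappa/2)=V+(\kappa^2-2\hbar)V''/24+\cdots$. Substitute (7) into (6) at $x-\kappa/2$ and remove a regular invertible factor. Modulo cubic terms, the following is regular:
$$e^{\frac\kappa2y'+\frac{\kappa^2}2W^{(1)\prime}-\frac{\hbar\gamma^2}{2\eta^4}}\cosh\Big(y+\kappa W^{(1)}+\hbar\big(W^{(2)}+\tfrac{V''}{24}\big)+\kappa^2\big(W^{(3)}+\tfrac{y''}8+\tfrac{V''}{24}\big)\Big).\tag{9}$$

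Put $\ell=\log\sinh y$ and $\psi=\theta+M_+-M_-$. At order $\kappa$, (9) says that $W^{(1)}\sinh y+\frac12y'\cosh y$ is regular. Since $\psi'\sinh y$ is regular,
$$W^{(1)}=\tfrac12(\psi-\ell)'=-\big(\tfrac12\log(1-z^{-2})+M_-\big)'.$$
Hence
$$d\mathcal F^{(1)}(g)=\operatorname{ev}g'-\langle g',M\rangle.\tag{10}$$

### 4.3. Order two

At each of $z=\pm1$, centre $\theta$ at that point and write $y=\text{const}+y_1\theta+y_3\theta^3+\cdots$. Sums below run over these two points. Put
$$k=\frac{y_1}3-\frac{y_3}{y_1^2},\qquad\Sigma=\sum\frac{y_3}{y_1^2},\qquad\Upsilon=\frac1{12}-\frac1{48}\sum\Big(y_1+\frac1{y_1}\Big).$$
Let $v=(\dot c+\dot\gamma(z+z^{-1}))/\eta$. The $\log\Lambda$-derivative of $y$ at fixed $\theta$ is $-\frac12\coth\theta+y_\theta v$, and it has no pole at $z=\pm1$. This gives $\dot\gamma/\gamma=\frac14\sum1/y_1$ and the expansions
$$2v=\frac1{y_1\theta}+\Big(\frac{\dot\gamma}\gamma-\frac1{6y_1}\Big)\theta+\cdots,\qquad\coth y=\frac1{y_1\theta}+k\theta+\cdots.$$
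Its $\theta$-coefficient gives $\dot y_1=\frac{3y_3}{2y_1}-\frac14+\frac{y_1\dot\gamma}{2\gamma}$, so $\dot J/J=\frac32\Sigma$.

By (8), the dot of $V_0-\langle V,V\rangle$ is $\gamma(V')_1=1-\frac12\sum y_1$. Also $\dot V_0=2\dot\gamma/\gamma-1$. So the dot of $\langle V,V\rangle$ is $-24\Upsilon$. Integration by parts gives $\oint V''\eta\,dx=\sum y_1-2$.

Now multiply the coefficients of $\hbar$ and $\kappa^2$ in (9) by $\eta/\sinh y$ and integrate. The results vanish, and $\oint W^{(i)}\eta\,dx=\dot{\mathcal F}^{(i)}$ for $i=2,3$. We use the following rule: if a form is invariant under $z\mapsto1/z$ and has poles only at $\pm1$, its integral over a circle $|z|>1$ is half the sum of those residues.

The coefficient of $\hbar$ gives
$$\dot{\mathcal F}^{(2)}=\oint\frac{\coth y\,d\theta}{8\sinh^2\theta}-\frac{\sum y_1-2}{24}=\frac1{16}\sum\Big(k-\frac1{3y_1}\Big)-\frac{\sum y_1-2}{24}=\Upsilon-\frac\Sigma{16}.$$

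The coefficient of $\kappa^2$, with $\ell'=y'\coth y$, gives
$$-\dot{\mathcal F}^{(3)}=\oint\Big[\frac{(\psi'\coth y)'}4+\frac{\psi'^2+\ell'^2}8\coth y+\Big(\frac{y''}8-\frac{2\ell''+y'^2}8\coth y\Big)+\frac{V''}{24}\Big]\eta\,dx .$$
Integrated by parts, the first term is $\frac12\oint\dot\ell\,d\psi$, where $\dot\ell=\sum_j\dot M_jz^j-\ell_\theta v$. We have $\oint(\psi_\theta-\ell_\theta)^2v\,d\theta=0$, since the integrand contains only negative powers of $z$. So the first two terms together equal
$$\tfrac12\big(M_0+\langle M,M\rangle\big)^{\boldsymbol\cdot}+\tfrac18\oint(\psi_\theta^2+\ell_\theta^2)(\coth y-2v)\,d\theta .$$
The residues of the last term are $\frac18\big(k-\frac{\dot\gamma}\gamma+\frac1{6y_1}\big)$. For the third term, use $\eta^2\ell''=-2\theta^{-2}-\frac13+O(\theta^2)$ and $\eta^2y''=-y_1/\theta+O(\theta)$. Its residues are $\frac k2+\frac1{12y_1}-\frac{y_1}4$. Adding,
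$$-\dot{\mathcal F}^{(3)}=\tfrac12\big(M_0+\langle M,M\rangle\big)^{\boldsymbol\cdot}-\tfrac5{16}\Sigma-\Upsilon .$$
Integrate from $\Lambda=0$, and use $\log J=M[1]+M[-1]=2M_0+4\operatorname{ev}M$. This gives
$$\mathcal F^{(2)}=-\tfrac1{24}\big(\log J+\langle V,V\rangle\big),\qquad\mathcal F^{(3)}-\mathcal F^{(2)}=\operatorname{ev}M-\tfrac12\langle M,M\rangle.\tag{11}$$

### 4.4. Passing to $S$

By universality we may take $S$ toric. Lift $f+g+F\,\mathrm{pt}$ to equivariant cohomology, where $g'=G$. By localization, the logarithm of the series in Theorem B is the nonequivariant limit of $\int_S\mathcal F(f+g+F\,\mathrm{pt})$, with $\kappa=K$ and $\hbar=c_2(S)$. This limit is
$$d\mathcal F^{(0)}(F)+\tfrac12d^2\mathcal F^{(0)}(g,g)+K\,d\mathcal F^{(1)}(g)+c_2(S)\mathcal F^{(2)}+K^2\mathcal F^{(3)}.$$
By (8), (10), (11) and $c_2(S)=12\chi-K^2$, it equals $\Xi$. ∎

## 5. The Seiberg–Witten sum

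We use the following standard facts for $b_1=0$ and $p_g>0$; see [FrM, DKO, CK].

- There are finitely many classes with $SW(a)\ne0$. They are algebraic and satisfy $a^2=aK$ and $SW(K-a)=(-1)^\chi SW(a)$.
- Blowing up a point multiplies $\sum SW(a)[a]$ by $1+[E]$.
- On a minimal surface of general type, this sum is $1+(-1)^\chi[K]$. On a K3 surface it is $1$.
- On a minimal elliptic surface, the basic classes are numerically proportional to the fibre $f$, and the sum is divisible by $(1-[f])^{\chi-2}$.

For basic classes we have $P_{jk}+Q_{jk}=K^2$ and $P_{jk}-Q_{jk}=\tilde a_j\tilde a_k$. Put $\{z\}=z^{-1/2}-z^{1/2}$ and
$$\Theta_{\rho,\xi}=\sum_{a_1,\dots,a_r}\prod_{j<k}\{z_jz_k\}^{P_{jk}}\{z_k/z_j\}^{Q_{jk}}\prod_jSW(a_j)(-1)^{ja_jK}(z_j^{-1}-z_j)^{K^2-\chi}$$
$$\times\, z_j^{(\rho K/2-\xi)\tilde a_j}\,e^{(K-a_j)\Gamma_+(z_j)+a_j\Gamma_-(z_j)}.$$
Write $a=a_r$ and $\sigma=z_r$. A summand of $\Theta_{\rho,\xi}$ is the corresponding summand of $\Theta_{r,\xi-a}$, with the same $\Gamma$, multiplied by
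$$SW(a)(-1)^{raK}(\sigma^{-1}-\sigma)^{K^2-\chi}\sigma^{K^2-\rho aK-\xi\tilde a}e^{(K-a)\Gamma_+(\sigma)+a\Gamma_-(\sigma)}\prod_{j<r}(1-\sigma z_j)^{P_{jr}}\Big(1-\frac\sigma{z_j}\Big)^{Q_{jr}}.\tag{12}$$
In particular, the summands do not depend on the choice of square roots.

**Lemma 5.** Regard the $z_j$ as independent variables in the annulus where $\Gamma_\pm$ converge. Then $J\Theta_{\rho,\xi}$ is holomorphic, and is invariant under permutations and inversions of the $z_j$.

*Proof.* Exchanging $(z_j,a_j)$ and $(z_{j+1},a_{j+1})$ multiplies a summand by $(-1)^{a_jK+a_{j+1}K+Q_{j,j+1}}=1$. Replacing $(z_r,a_r)$ by $(z_r^{-1},K-a_r)$ multiplies it by $(-1)^{\chi+rK^2+(K^2-\chi)+(r-1)K^2}=1$. This proves invariance.

Poles can occur only on the divisors $z_j=z_k^{\pm1}$ and $z_j=\pm1$. Each is fixed pointwise by a reflection in the group, so an invariant function has even order along it. An invariant function with at most simple poles is therefore holomorphic.

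By the blowup formula, $\Theta$ is a product of the sum for the minimal model and one factor for each exceptional class $E$. That factor is the same sum with $K=E$, $\chi=0$, $a_j\in\{0,E\}$ and $SW=1$. It is invariant by the same calculation. Its poles are at most simple, so it is holomorphic.

On the minimal model, $P_{jk},Q_{jk}\ge0$. In the general type case, Noether's inequality $K^2\ge2\chi-6$ and $K^2\ge1$ give $K^2-\chi+2\ge-1$. So after multiplication by $J$ the poles are at most simple.

In the remaining cases $K^2=0$ and the sum factors over $j$. The $j$th sum evaluates $\sum SW(a)[a]$ on the character $a\mapsto z_j^{2a\xi}e^{a(\Gamma_--\Gamma_+)(z_j)}$. This character is trivial at $z_j=\pm1$, so the sum vanishes there to order at least $\chi-2$. Thus $J\Theta$ has no pole. ∎

The estimate at $z_j=\pm1$ is the superconformal simple type property of [MMP].

Now substitute the roots of (3). Put $\nu(\xi)=\xi(\xi-K)/2$ and $d_{\rho,\xi}=\rho\xi K-\xi^2+(\rho^2-1)\chi$, and define
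$$\mathcal Z_{\rho,\xi}=(-1)^{\nu(\xi)}\gamma^{d_{\rho,\xi}}e^{\Xi+\xi\Gamma_0}\,\Theta_{\rho,\xi}.$$
An invariant holomorphic function of the $z_j$ is holomorphic in the elementary symmetric functions of the $z_j+z_j^{-1}$. So Lemma 5 gives:
$$J\mathcal Z_{\rho,\xi}\ \text{ is holomorphic for all small }(c,\gamma,\delta)\text{ with }\gamma\ne0.\tag{13}$$

**Lemma 6.** Let $\delta=\Omega=0$. The class $\Phi(\mathcal E(-\xi/\rho))$ corresponds to the twisted insertion
$$\big(V,\ G+\xi V/\rho,\ F-\xi G/\rho-\xi^2V/2\rho^2\big).$$
For this insertion,
$$\mathcal Z_{\rho,\xi}=(-1)^{\nu(\xi)}\,i^{r\chi-r\xi K}\,(iq)^{d_{\rho,\xi}}\,\mathcal R,$$
where $\mathcal R$ is formed from $(V,G,F)$.

*Proof.* The first statement follows from the definition of $p$.

On $|z|=2$, for small $\gamma$, the form $\log(1-e^{-2y})\,dy=\frac12d\operatorname{Li}_2(e^{-2y})$ is exact. Expanding its logarithm by (3) and integrating gives
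$$\rho M_0-\langle M,V\rangle+\operatorname{ev}V+\tfrac12\sum_j(V_++V_-)(z_j)=0.\tag{14}$$
The twisted value of $\Xi+\xi\Gamma_0$ is
$$\Xi+\frac{\xi^2-\rho\xi K}{2\rho}V_0+\frac{\xi K}\rho\big(\rho M_0-\langle M,V\rangle+\operatorname{ev}V\big).$$
The exponent in the $j$th factor of $\Theta$ increases by
$$\frac{\xi K}{2\rho}(V_++V_-)(z_j)-\frac{\xi\tilde a_j}\rho U(z_j).$$
After cancelling by (14), use $\gamma=iqe^{V_0/2\rho}$ and $i\rho\vartheta_j+U(z_j)=\pi ij$. The latter gives
$$(-1)^{ja_jK}z_j^{(\rho K/2-\xi)\tilde a_j}e^{-\xi\tilde a_jU(z_j)/\rho}=i^{jK^2}e^{-\pi ij\xi K/\rho}\,\varepsilon^{ja_j\xi}\,e^{-K\tilde a_jU(z_j)/2}.$$
Finally, $\{e^{i\vartheta}\}=-2i\sin(\vartheta/2)$, so passing to sines contributes $(-i)^{r(K^2-\chi)+\binom r2K^2}$. The constant phases multiply to $i^{r\chi-r\xi K}$. ∎

## 6. Proof of Theorem A

### 6.1. Mochizuki's formula

Write $\mathrm{Eu}(\mathcal A,\mathcal B)$ for the equivariant Euler class of $R\mathcal Hom_\pi(\mathcal A,\mathcal B)$. We define linear functionals $D_{\rho,\xi,N}$ on series in the descendents of a formal class with rank $\rho$, first Chern class $\xi$ and Euler characteristic $\rho\chi-N$. Set
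$$D_{1,\xi,N}(P)=\int_{S^{[N+\nu(\xi)]}}P(\mathcal I(\xi)).$$
For $\rho\ge2$, let $\mathcal E^\flat$ be the formal class of rank $r$, and put $\mathcal A=\mathcal I(a)e^m$ and $\mathcal B=\mathcal E^\flat e^{-m/r}$. Set
$$D_{\rho,\xi,N}(P)=-\frac\rho r\sum_{a,\ n\ge0}SW(a)\operatorname*{Res}_{m=0}\frac{dm}m(-m)^{\rho\chi-N}D_{r,\xi-a,N-n}(P_{a,n}),\tag{15}$$
$$P_{a,n}=\int_{S^{[n]}}\mathrm{Eu}(\mathcal O(a)^{[n]})\,P(\mathcal A+\mathcal B)\,\frac{\mathrm{Eu}(\mathcal A,\mathcal B)\,\mathrm{Eu}(\mathcal B,\mathcal A)}{\mathrm{Eu}(\mathcal Oe^m,\mathcal B)}.$$
Counting degrees shows that $D_{\rho,\xi,N}$ sees only the part of degree $\mathrm{vd}=2\rho N-d_{\rho,\xi}$. So the sums are finite.

**Mochizuki's theorem** ([Mo, Thm. 7.5.2], in the normalization of [GK, §2.1]). *After twisting the sheaves in $\mathcal M$ by a sufficiently high power of $H$, we have $N<2\chi$ and*
$$\int_{[\mathcal M]^{\rm vir}}\Phi(\bar{\mathbb E})=D_{\rho,\xi,N}\big(\Phi(\mathcal E(-\xi/\rho))\big).$$

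The formula in [GK] is (15) iterated, with $m=-t_1,-t_2,\dots$. Its summation is restricted by inequalities of Hilbert polynomials, and it requires the reduced Hilbert polynomial to exceed that of $K$. These conditions hold automatically after a large twist, because there are finitely many basic classes. A global universal sheaf is not needed [GK, Remarks 2.4, 2.5]. Twisting changes neither side of Theorem A.

**Proposition 7.** Put $C_1=\frac12$ and $C_\rho=(-1)^{\rho\chi}\frac\rho rC_r$. If $N<2\chi$, then on the curve $\delta=\Omega=0$,
$$D_{\rho,\xi,N}(\Phi)=(-1)^{\rho N}C_\rho\operatorname*{Res}_{\gamma=0}\Lambda^{-N}\mathcal Z_{\rho,\xi}\,d\log\Lambda .$$

Theorem A follows from this and Lemma 6. Indeed, $\Lambda=(iq)^{2\rho}$ and $C_\rho=\frac\rho2\,i^{-\chi(\rho^2+\rho-2)}$. Also $\mathrm{vd}=2\rho N+2\nu(\xi)-r\xi K-(\rho^2-1)\chi$. So the constants multiply to $\rho^2i^{\rm vd}$, and the integral is
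$$\rho^2i^{\rm vd}\operatorname*{Res}_{q=0}\,(iq)^{-\rm vd}\,\mathcal R\,\frac{dq}q=\rho^2[q^{\rm vd}]\mathcal R.$$

### 6.2. Proof of Proposition 7

For $\rho=1$ this is Theorem B combined with Lemma 6. Let $\rho\ge2$ and assume the result in rank $r$. Fix a small $m\ne0$. A superscript $\flat$ marks rank $r$ quantities.

**Step 1: reduce to the curve.** By Grothendieck–Riemann–Roch, for $E\in K(S)$ the class $\mathrm{Eu}(\mathcal B,Ee^u)$ is given by the insertion
$$\big(-\operatorname{rk}E,\ \ \tfrac12\operatorname{rk}(E)K-c_1(E),\ \ \chi(E)\big)\cdot L_u,\qquad L_u=\log(u-x).$$
Serre duality gives $\mathrm{Eu}(Ee^u,\mathcal B)=(-1)^{\chi(E,\mathcal B)}\mathrm{Eu}(\mathcal B,E(K)e^u)$.

Apply Lemma 4 to
$$\Psi(\mathcal C)=\Phi(\mathcal Ce^m)\,\mathrm{Eu}(\mathcal Ce^m,\mathcal B)\,\mathrm{Eu}(\mathcal B,\mathcal Ce^m).$$
This is allowed because, by Künneth, $\log\Psi$ is linear in the descendents of $\mathcal C$. One Euler class in $\Psi(\mathcal O)$ cancels the denominator of $P_{a,n}$.

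Put $u=m-h$ and $Y(u)=\mathrm{Eu}(\mathcal B,\mathcal O_{\rm pt}e^u)$. Then $\varphi=(-1)^re^{V(u)}Y(u)^{-2}$. Using $a^2=aK$, for $P=\Phi$ we obtain
$$P_{a,n}=(-1)^{raK+a(\xi-a)}[h^n]\,\varphi^n\Big(1-\frac{h\varphi'}\varphi\Big)^{aK+1}\big(Y(u)e^{-V(u)/2}\big)^{aK}e^{F(m)+aG(u)}\,\Phi^\flat(\mathcal B),$$
where
$$V^\flat=V-L_m,\qquad G^\flat=G+\tfrac K2L_m-2aL_u,\qquad F^\flat=F+\chi L_m.$$

**Step 2: sum over $n$.** Since $N-n<2\chi$, the induction hypothesis applies. The twist by $e^{-m/r}$ translates $x$, so the constraint becomes $\Omega^\flat=-m$.

The hypothesis depends on $F^\flat$ only through $\exp(rF_0^\flat-\langle F^\flat,V^\flat\rangle)$. Differentiating in $F^\flat$ shows that extra factors $p(g\,\mathrm{pt})$ may be replaced inside the residue by $rg_0-\langle g,V^\flat\rangle$. This number is $O(\gamma^k)$ for $g=(x+m/r)^k$, so the rule extends to power series in these descendents. Thus we may put
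$$Y(u)=\exp\big(r(L_u)_0-\langle L_u,V^\flat\rangle\big).$$
Summing over $n$ by (5) gives
$$D_{\rho,\xi,N}(\Phi)=-(-1)^{\rho N}C_\rho\operatorname*{Res}_{m=0}\frac{dm}m\operatorname*{Res}_{\gamma=0}\,(m\Lambda^\flat)^{-N}\mathcal X\,d\log\Lambda^\flat,\tag{16}$$
$$\mathcal X=m^{\rho\chi}\sum_aSW(a)(-1)^{raK+a(\xi-a)}e^{F(m)+aG(u)}\Big(\big(1-\tfrac{h\varphi'}\varphi\big)Y(u)e^{-V(u)/2}\Big)^{aK}\mathcal Z^\flat_{r,\xi-a}.$$
Here $h$ is the small solution of $h=(-1)^r\Lambda^\flat\varphi(h)$.

**Step 3: identify the new root.** Define $\delta$ by $m=c+\delta+\gamma^2/\delta$, choosing the solution with $\delta\to\rho m/r$ as $\gamma\to0$. Put
$$w=\gamma/\delta,\qquad\omega=m\delta/\gamma^2=1+\delta(c+\delta)/\gamma^2.$$
Then $L_m=\log\delta+\lambda_w$, and hence
$$\Omega^\flat+m=\Omega+\delta,\qquad m\Lambda^\flat=\omega\Lambda,\qquad2\sinh y^\flat=-we^{-\lambda_w/2}\mathcal N.$$
At $\gamma=0$, the Weierstrass polynomial of (3) is $(x-c)^{r-1}(x-m)$. So $\mathcal N$ has the $r-1$ pairs of roots of the rank $r$ problem, and one more pair $\sigma^{\pm1}$ with $\sigma=z_r\sim w$. Therefore
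$$M^\flat=M+\lambda_\sigma-\tfrac12\lambda_w+\log(w/\sigma).\tag{17}$$

For $u=x(z)$ with $z/w$ near $1$, we have $h=\delta(1-wz)(1-w/z)$. By (2), $Y(u)=(\gamma/z)^re^{V_+(z)}/(1-wz)$. Consequently
$$h-(-1)^r\Lambda^\flat\varphi(h)=\gamma(1-wz)z^re^{U(z)}\mathcal N(z).$$
So the Lagrange–Bürmann solution is the new root, $u=x(\sigma)$. Differentiating in $h$ there gives
$$\Big(1-\frac{h\varphi'}\varphi\Big)Y(u)e^{-V(u)/2}=\gamma^r\sigma^{1-r}(\sigma^{-1}-\sigma)\,e^{M[\sigma]-V_0/2}\prod_{j<r}(1-\sigma z_j)\Big(1-\frac\sigma{z_j}\Big).\tag{18}$$
Since $L_u=\log(\gamma/\sigma)+\lambda_\sigma$, (17) also gives $\Gamma^\flat=\Gamma+\tilde aL_u$.

**Step 4: recover the symmetric expression.** We claim that
$$\mathcal X=\omega^{\rho\chi}e^{F_+(\delta/\gamma)}\mathcal Z_{\rho,\xi}.\tag{19}$$
We list the factors of $\mathcal X$, using (2) and (17).

(a) The factor $m^{\rho\chi}e^{F(m)}$ and the terms of $\Xi^\flat$ not involving $\Gamma^\flat$ give the corresponding part of $e^\Xi$, multiplied by
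$$\omega^{\rho\chi}e^{F_+(1/w)}\gamma^{(2\rho-1)\chi}(\sigma^{-1}-\sigma)^{-\chi}.$$
Here $F(m)=F_0+F_+(w)+F_+(1/w)$, and the terms in $F_+(w)$, $V_+(w)$ and $\log(1-w^2)$ cancel.

(b) The other terms of $\Xi^\flat+(\xi-a)\Gamma^\flat_0$ give the rest of $e^\Xi$, multiplied by
$$e^{(\xi-a)\Gamma_0+\tilde a\Gamma_+(\sigma)}(1-\sigma^2)^{K^2-aK}(\gamma/\sigma)^{\xi\tilde a+aK}.$$

(c) The factor $e^{aG(u)}$ and the $aK$-th power of (18) give
$$e^{a\Gamma[\sigma]}\Big(\gamma^r\sigma^{1-r}(\sigma^{-1}-\sigma)\prod_{j<r}(1-\sigma z_j)(1-\sigma/z_j)\Big)^{aK}.$$

(d) Replacing $\Gamma$ by $\Gamma^\flat$ multiplies a summand of $\Theta_{r,\xi-a}$ by
$$\prod_{j<r}(1-\sigma z_j)^{(K-a_j)\tilde a}(1-\sigma/z_j)^{a_j\tilde a}.$$

Now use the identities
$$(K-a_j)\tilde a+aK=P_{jr},\qquad a_j\tilde a+aK=Q_{jr},$$
$$\nu(\xi)-\nu(\xi-a)=a(\xi-a),\qquad d_{\rho,\xi}-d_{r,\xi-a}=(2\rho-1)\chi+\xi\tilde a+\rho aK.$$
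The factors above combine into $\omega^{\rho\chi}e^{F_+(\delta/\gamma)}$, the prefactor of $\mathcal Z_{\rho,\xi}$, and exactly the multiplier (12). This proves (19).

**Step 5: take the residue.** Write (16) as an integral over circles $|m|=R_1$ and $|\gamma|=R_2$, with $R_2\ll R_1\ll1$, and integrate over $m$ first. For fixed $\gamma$, the variable $\delta$ winds once around $0$. The constraint $\Omega+\delta=0$ defines $c$ as a holomorphic function of $(\gamma,\delta)$ near the origin.

At fixed $\gamma$ we have $dc\wedge dm=(1-w^2)\,dc\wedge d\delta$. Taking the Poincaré residue along the constraint gives
$$\frac{dm}{\partial_c\Omega^\flat}=(1-w^2)\frac{d\delta}{\partial_c\Omega}.$$
By (17), $J^\flat=-Jw^2/(1-w^2)$. Also $w^2\delta/m=1/\omega$. Using (4) in rank $r$ and (19), formula (16) becomes
$$D_{\rho,\xi,N}(\Phi)=(-1)^{\rho N}C_\rho\oint\frac{d\gamma}\gamma\oint\frac{d\delta}\delta\ \omega^{\rho\chi-N-1}\,e^{F_+(\delta/\gamma)}\,\Lambda^{-N}\,\frac{2J\mathcal Z_{\rho,\xi}}{\partial_c\Omega}.$$
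Since $N<2\chi$, the exponent of $\omega$ is nonnegative. By (13), the only pole in $\delta$ is the displayed simple pole at $\delta=0$. There $\omega=1$, $F_+=0$ and $\Omega=0$. Cauchy's formula and (4) give the proposition. ∎

## 7. Proofs of the corollaries

### Corollary 1

Take $V=0$, $G=-xL$ and $F=-ux^2/2$. Then $c=0$, $\gamma=iq$, $M=U=0$ and $\vartheta_j=\pi j/\rho$. Hence
$$\Xi=(\rho u+L^2/2)q^2,\qquad\Gamma_\pm(z)=-iqLz^{\pm1}.$$
Theorem A gives the stated formula, because $\prod_j2\sin\vartheta_j=\rho$, $\sum_j\cos\vartheta_j=0$ and $P_{jk}=K^2-Q_{jk}$.

To identify $B$, consider the exceptional factor in Lemma 5 with $\Gamma=0$ and $\xi=0$. It is holomorphic on $(\mathbb C^*)^r$. By (12), as $z_r\to0$ it tends to the same factor in one fewer variable. By inversion symmetry it is bounded, hence constant, in $z_r$. By induction it equals $1$. At $z_j=e^{\pi ij/\rho}$, the phase calculation of Lemma 6 evaluates it as $B^{-1}\sum_I\prod_{j\in I,k\notin I}\beta_{jk}$. ∎

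### Corollary 2

Put $l=\log(1+x)$. By Grothendieck–Riemann–Roch, the insertion is
$$V=sl,\qquad G=\big(\tfrac s2K-c_1(\alpha)\big)l-xL,\qquad F=-\chi(\alpha)l-ux^2/2,$$
with $\chi(\alpha)=s\chi+\frac12c_1(\alpha)(c_1(\alpha)-K)-c_2(\alpha)$.

The defining equations are solved by $c=-st^2/\rho$ and $\gamma=itA^{1/2}$. With $b=itA^{-1/2}$, we have $l=\log A+\lambda_{-b}$ and $1-b^2=\hat A/A$. Therefore
$$e^{\rho l_0-s\langle l,l\rangle}=\mathsf V,\qquad\langle l,x\rangle=-t^2,\qquad\langle x,x\rangle=-At^2,$$
$$\rho(x^2)_0-s\langle x^2,l\rangle=-2\rho t^2(1+\phi/2),\qquad J=\rho^2(1+\phi)/\hat A.$$
Substitution in Theorem A gives the stated factors for $c_2(\alpha)$, $L^2$, $c_1(\alpha)L$ and $u$. It also gives
$$\mathsf W^2=\mathsf V^{-1}\hat A/A,\qquad\mathsf X^2=\mathsf V^{-2s}(\hat A/A)^{s^2}A^{s(\rho^2-1)/\rho}\rho^2/J,$$
which are the stated values. The remaining factors have the stated shape, since $a_jK=a_j^2$.

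For algebraicity, note that $e^{|s|\lambda_{-b}/2}\,2\sinh y$ is a Laurent polynomial in $z$ with coefficients in $\mathbb Z[b]$. So the $z_j$ are algebraic in $b$, and
$$M=\log C+\sum_i\lambda_{u_i}-\tfrac{|s|}2\lambda_{-b},$$
where $C$ is algebraic and the $u_i$ are the roots tending to $0$. By (2), each of $\mathsf Y,\mathsf Z,\mathsf Y_j,\mathsf Z_{jk}$ is a finite product of rational powers of algebraic functions. The series $\mathsf S,\mathsf S_j$ are linear combinations of $\gamma b$, $\gamma u_i$ and $\gamma z_j^{\pm1}$. ∎

### Corollary 3

Use Theorem B with the preceding notation, $\rho=1$ and $s=k+1$. Then $A=(1-kb^2)^{-1}$, so $q^2=-b^2(1-kb^2)^{k-1}$. Factor
$$\frac{z(1+b/z)^{k+1}-z^{-1}(1+bz)^{k+1}}{z-z^{-1}}=C\,R(z),\qquad R(z)=\prod_{i=1}^{k-1}(1-u_iz)(1-u_i/z).\tag{20}$$
Up to its constant term, $\Gamma=K\sum\lambda_{u_i}-c_1(\alpha)\lambda_{-b}$. Put $\Pi=\prod_{i,j}(1-u_iu_j)$ and $\Delta=\prod_i(1-u_i^2)$. Then (2) gives
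$$A_3=\prod_i(1+bu_i)^{-1},\qquad A_4^2=\Pi\Delta A_3.$$

Put $v_i=(u_i+b)/(1+bu_i)$ and $\alpha_i=u_i/v_i$. The equation $R(u_i)=0$ says $\alpha_i^{k+1}=u_i^2$. Hence $u_iv_i=\alpha_i^k$ and $v_i^2=\alpha_i^{k-1}$. Since $b=(v_i-u_i)/(1-u_iv_i)$, the $\alpha_i$ solve the equation in the statement. They are its $k-1$ distinct small solutions, because $\alpha_i\sim u_i/b$ and the $u_i$ are asymptotic to the distinct $(k-1)$th roots of $b^{k+1}$.

Direct expansion gives
$$1-\alpha_i\alpha_j=(1-u_iu_j)\frac{1+u_i/v_j}{1+u_i/b},\qquad1-\alpha_i^k\alpha_j^k=(1-u_iu_j)\frac{1+u_iv_j}{1+u_ib}.$$
The product of both expressions over all $i,j$ is $\Pi^2\prod_j\big(R(-v_j)/R(-b)\big)$. From (20),
$$CR(-b)=(1-b^2)^k,\qquad\frac{R(-v_j)}{R(-b)}=\frac{1-\alpha_j^{2k}}{(1+bu_j)^{k-1}(1-u_j^2)}.$$
So the product $\mathcal P$ in parentheses in Corollary 3 equals $\Pi^2A_3^{k-1}/\Delta$. Therefore
$$(A_4A_3^k)^8=\mathcal P^2\,\big(\Delta^2A_3^{2k+2}\big)^3.$$

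It remains to compute the last factor. Evaluating (20) at $z=\pm1$ gives $C^2\Delta^2=(1-b^2)^k(1-k^2b^2)$. Its leading coefficient gives $C\prod u_i=(-1)^kb^{k+1}$, so $C^2=(b^2/\prod\alpha_i)^{k+1}$. Also $R(-b)=A_3^{-2}\prod\big(u_i/(b\alpha_i)\big)$, which gives $b^2/\prod\alpha_i=(-1)^kA_3^2(1-b^2)^k$. Combining these,
$$\Delta^2A_3^{2k+2}=\frac{1-k^2b^2}{(1-b^2)^{k^2}}.\qquad∎$$
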